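\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{THM}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\F{\mathcal F}
\def\D{\mathbb D}
\def\V{\mathbb V}
\def\U{\mathbb U}
\def\LL{\mathbb L}
\def\MM{\mathbb M}
\def\OO{\mathcal O}
\def\g{\mathfrak g}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title[Riemannian foliations with dense leaves]{On the structure of holomorphic Riemannian foliations with dense leaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Touzet, a codimension one foliation on a projective manifold whose conormal bundle is pseudoeffective but not abundant is pulled back from a polydisk quotient. We show that the manifold need not be such a quotient, even for a regular foliation on a surface. Namely, we construct a surface with $c_1^2/c_2=23/10$ carrying a regular transversely hyperbolic foliation with dense leaves. This answers the question left open by Brunella's 1997 classification. We then show that the arithmetic origin of these foliations persists in every codimension. Up to a flag bundle, every holomorphic Riemannian foliation with a dense leaf on a projective manifold comes from Shimura varieties and abelian schemes.
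\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Throughout the paper, $X$ is a connected complex projective manifold, $\tilde X$ is its universal cover and $\F$ is a holomorphic foliation of codimension $q$ on $X$. A regular foliation is {\bf Riemannian} if its normal bundle has a metric invariant by holonomy. It is {\bf transversely hyperbolic} if $q=1$ and this metric has constant negative curvature.

The basic example lives on a quotient $\Gamma\backslash(D\times D')$, where $D$ and $D'$ are bounded symmetric domains of positive dimension and $\Gamma$ is a torsion free irreducible lattice. The projection to $D$ defines on it a foliation with dense leaves, called {\bf tautological}.

Touzet \cite{To} proved that in codimension one this example accounts for every failure of abundance of the conormal bundle. If $N_\F^*$ is pseudoeffective and has Kodaira dimension $-\infty$, then $\F$ has a (mildly singular) transversely hyperbolic structure, and it is the pull-back of a tautological foliation by a morphism to a polydisk quotient. Two questions follow. When $\F$ is regular and $X$ is a surface, must $X$ itself be a bidisk quotient? And what happens in higher codimension?

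The first question is older than Touzet's theorem. Brunella's list \cite{Br} of regular foliations on compact surfaces is explicit, except for the transversely hyperbolic foliations with dense leaves. He asked whether these exist only on quotients of the bidisk. Claudon and Touzet record the problem as open in the introduction of \cite{CT}. The answer is negative.

\begin{THM}\label{A}
There is a smooth projective surface $S$ with a regular transversely hyperbolic foliation $\F$, all of whose leaves are dense, such that $K_S$ and $K_\F$ are ample and
$$c_1^2(S)=\frac{23}{10}\,c_2(S).$$
In particular, the universal cover of $S$ is not the bidisk.
\end{THM}

Thus Kodaira fibrations have an analogue with dense leaves.

We turn to the second question. In the next two statements, the foliations may be singular.

\begin{THM}\label{B}
Let $D$ be an irreducible bounded symmetric domain. Let $f:\tilde X\to D$ be a holomorphic map of generic rank $\dim D$, equivariant for a representation $\pi_1(X)\to\Aut D$. Then one of the following holds.
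\begin{enumerate}
\item The foliation $\ker df$ is algebraically integrable.
\item After a finite \'etale cover of $X$, there is a morphism $\Psi:X\to\Gamma\backslash(D\times D')$ whose lift has first component $f$. Here $D'$ is a bounded symmetric domain of positive dimension and $\Gamma$ is an irreducible arithmetic lattice. So $\ker df$ is the pull-back of a tautological foliation.
\end{enumerate}
\end{THM}

A reducible domain is treated factor by factor. To include Euclidean directions, we call {\bf Kuga datum} on $X$ a triple $(f,\V,\eta)$ where
\begin{itemize}
\item $f:\tilde X\to D$ is an equivariant holomorphic map to a bounded symmetric domain, possibly a point;
\item $\V$ is a polarized real variation of Hodge structure of type $\{(-1,0),(0,-1)\}$, whose Hodge decomposition is flat along $\ker df$;
\item $\eta$ is a closed real $1$-form with values in $\V$, which is complex linear for the complex structure $\V\simeq\V^{-1,0}$;
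\item $(df,\eta)$ is generically surjective.
\end{itemize}
Its foliation is $\ker df\cap\ker\eta$. When $D$ is a point, $\V$ is unitary and the foliation is transversely Euclidean.

Forms of this kind arise from an abelian scheme $A\to X$ with a section $s$. The differential of the real period coordinates of $s$ is a closed complex linear form $\eta_s$ with values in $H_1(A/X,\R)$.

\begin{THM}\label{C}
Let $(f,\V,\eta)$ be a Kuga datum whose foliation has codimension $q$ and has no nonconstant rational first integral. After a finite \'etale cover of $X$, there are an abelian scheme $A\to X$, a section $s$, and a surjective morphism of real variations of Hodge structure $\varphi:H_1(A/X,\R)\to\V$ such that
$$\eta=\varphi(\eta_s)+\sum_i\beta_i .$$
The sum is finite and possibly empty. Each $\beta_i$ is a closed form with values in a direct factor $\V_i$ of $\V$, and $(\V_i,\beta_i)$ is pulled back by a rational map from a variety of dimension less than $q$.
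\end{THM}

So the foliation is the pull-back by $s$ of a foliation on $A$ which is linear on the fibers. The last statement shows that Theorems \ref{B} and \ref{C} cover all Riemannian foliations with a dense leaf, with no assumption on the curvature.

\begin{THM}\label{D}
Let $\F$ be a regular Riemannian holomorphic foliation on $X$ with a dense leaf. Then $\F$ is defined by an equivariant submersion from $\tilde X$ to a homogeneous K\"ahler manifold $M$. There is an equivariant bundle $M\to M'$, whose fibers are flag manifolds or points, such that the foliation defined by $\tilde X\to M'$ is that of a Kuga datum $(f,\V,\eta)$. Theorem \ref{C} applies to this datum, and each irreducible component of $f$ falls under case (2) of Theorem \ref{B}.
\end{THM}

Here is how the proofs go. The surface of Theorem \ref{A} is a double cover of a compact bidisk quotient, branched along disjoint Shimura curves. The difficulty is that the branch divisor must be divisible by $2$. Kodaira's method is to kill the obstruction in abelian covers, but irreducible bidisk quotients have $b_1=0$. We use instead a coincidence special to one quaternion algebra over $\Q(\sqrt{41})$. Three Shimura curves on the associated surface satisfy
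$$C_7-C_3+2C_6\equiv\tfrac12K ,$$
and $C_3\cup C_7$ is smooth. The metaplectic group then provides a fourth root of the canonical class $K$.

For Theorem \ref{B}, a foliation which is not algebraically integrable forces the monodromy to depend on more than $\dim D$ parameters. The monodromy is then rigid and integral, so all its Galois conjugates underlie variations of Hodge structure. If one of them were not of Hermitian type, Griffiths transversality would produce a developing map of too small a rank. For Theorem \ref{C}, we apply the same principle to affine representations. Theorem \ref{D} rests on the structure of homogeneous K\"ahler manifolds.

Let us say what is borrowed from earlier work.
\begin{itemize}
\item Branching along geodesic curves is the idea of Kodaira and Atiyah \cite{Kod,At}. It was used for ball quotients in \cite{Zh,ST}. We recall, without having been able to check it, that \cite{Br2} proposes it for the present problem and attributes it to Nicolau. Our contribution is the existence of the covering. The congruence that separates our curves is modelled on \cite{HZ}.
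\item When $D$ is the disk, Theorem \ref{B} is due to Touzet, who relies on Corlette and Simpson \cite{CS}; see also \cite{PRT}. Claudon and Touzet \cite{CT} showed that a regular K\"ahler foliation with quasi-negative Ricci curvature is the intersection of a fibration and a transversely symmetric foliation. They also observed that the monodromy of the latter is a factor of an integral variation of Hodge structure. Theorem \ref{B} adds that it comes from a Shimura variety.
\item Lemma \ref{rank} is a generic form of the Ax--Schanuel theorem of \cite{BCFN}; we give a short direct proof. Playing horizontality against Ax--Schanuel is an idea of \cite{BKU}. Lemma \ref{jump} extends the argument of \cite{To} for the Euclidean type.
\end{itemize}

In higher codimension we assume the transverse structure. We do not derive it from pseudoeffectivity of $\det N_\F^*$, as \cite{To} does for $q=1$. Section \ref{surface} is independent of the others.

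\section{An analogue of Kodaira fibrations with dense leaves}\label{surface}

\subsection{A quaternionic surface}

On $V=\Q^4$, consider the quadratic form
$$Q(a,b,c,d)=6a^2+2ab+7b^2-41(c^2+d^2),$$
and put $(v,w)=Q(v+w)-Q(v)-Q(w)$. The form is equivalent to $\langle7,7\cdot41,-41,-41\rangle$, so it has signature $(2,2)$ and discriminant $41$. Since $41$ and $-7$ are squares in $\Q_2$, it is equivalent over $\Q_2$ to $\langle-1,-1,-1,-1\rangle$, which is anisotropic. In an anisotropic $2$-adic space, the vectors of integral norm form a lattice. Hence
$$\Lambda=\{v\in\Z[\tfrac12]^4: Q(v)\in\Z\}$$
is a lattice.

Let $\ell(v)\in\mathbb F_{41}$ be the class of $6a+b$. From $6Q=(6a+b)^2+41(b^2-6c^2-6d^2)$ we get, for $v,w\in\Lambda$,
\begin{equation}\label{cong}
6Q(v)\equiv\ell(v)^2,\quad 3(v,w)\equiv\ell(v)\ell(w),\quad (v,w)^2\equiv4Q(v)Q(w)\pmod{41}.
\end{equation}

The even Clifford algebra $B=C^+(V)$ is a quaternion algebra over $E=\Q(\sqrt{41})$, split at both real places. Its group $B^1$ of elements of norm one is $\mathrm{Spin}(V)$. Define an order $\OO\subset B$ by its localizations:
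\begin{itemize}
\item For $p\nmid82$, the lattice $\Lambda_p$ is unimodular. We take $\OO_p=C^+(\Lambda_p)\simeq M_2(\OO_E\otimes\Z_p)$.
\item For $p=41$, the dual of $\Lambda_p$ with the form $41Q$ is the sum of a unimodular ternary lattice and a line whose norm has valuation one. We take its even Clifford order, which is $M_2(\Z_{41}[\sqrt{41}])$.
\item For $p=2$, which splits in $E$, the algebra $B_2$ is a product of two division algebras. We take its unique maximal order.
\end{itemize}
So $B$ ramifies exactly at the two primes above $2$, and $\OO$ is maximal. Each $\OO_p^1$ preserves $\Lambda_p$ and is a maximal compact subgroup of $B_p^1$. Therefore $\OO^1$ is the full stabilizer of $\Lambda$ in $\mathrm{Spin}(V)$. Put $\Gamma=\OO^1/\{\pm1\}$.

By \eqref{cong}, $\OO^1_{41}$ preserves $\ell$ up to sign. This group is perfect, so
\begin{equation}\label{ell}
\ell\circ\gamma=\ell\quad\text{for all }\gamma\in\Gamma.
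\end{equation}

The space $\mathcal D$ of negative definite planes in $V_\R$ is the bidisk, and $\Gamma$ acts on it as an irreducible cocompact lattice. Siegel's formula gives
$$\zeta_E(-1)=\tfrac1{30}\bigl(\sigma_1(10)+\sigma_1(8)+\sigma_1(4)\bigr)=\tfrac43 .$$
By the volume formula \cite{Shi}, the orbifold Euler number is
\begin{equation}\label{euler}
e(\Gamma\backslash\mathcal D)=2\zeta_E(-1)(2-1)^2=\tfrac83 .
\end{equation}

\subsection{Three Shimura curves}

For $Q(v)>0$, let $\mathcal D_v\subset\mathcal D$ be the set of planes orthogonal to $v$. It is the graph of an automorphism of the disk, so it is transverse to both tautological foliations. Two distinct disks $\mathcal D_v$ and $\mathcal D_w$ meet if and only if $(v,w)^2<4Q(v)Q(w)$, and then they meet in one point. The vectors
$$v_3=(\tfrac32,1,\tfrac12,\tfrac12),\qquad v_6=(1,0,0,0),\qquad v_7=(0,1,0,0)$$
lie in $\Lambda$, and $Q(v_m)=m$. Let $\mathcal C_m$ be the union of the $\Gamma$-translates of $\mathcal D_{v_m}$.

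\begin{lemma}\label{disjoint}
Each $\mathcal C_m$ is a disjoint union of disks, and $\mathcal C_3$ meets neither $\mathcal C_6$ nor $\mathcal C_7$.
\end{lemma}

\begin{proof}
Suppose two distinct disks, given by vectors of norms $m$ and $m'$, meet. By \eqref{cong}, $4mm'-41j$ is a square for some integer $j\geq1$. Its nonnegative values are:
$$\begin{array}{c|ccccc}
(m,m')&(3,3)&(6,6)&(7,7)&(3,6)&(3,7)\\ \hline
4mm'-41j&\text{none}&103,62,21&155,114,73,32&31&43,2
\end{array}$$
None of them is a square.
\end{proof}

\begin{lemma}\label{area}
The orbifold Euler numbers of $\Gamma\backslash\mathcal C_3$, $\Gamma\backslash\mathcal C_6$, $\Gamma\backslash\mathcal C_7$ are $-\frac13$, $-\frac13$, $-1$.
\end{lemma}

\begin{proof}
Let $v=v_m$, and let $p_0$ be the odd prime dividing $m$. Since $\ell(v)\neq0$, no element of $\Gamma$ sends $v$ to $-v$, by \eqref{ell}. So the stabilizer of $\mathcal D_v$ is $R^1/\{\pm1\}$, where $R=\OO\cap C^+(v^\perp)$. This is an order in the indefinite rational quaternion algebra $C^+(v^\perp)$. We compute it locally.

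For $p\nmid82p_0$, the lattice $v^\perp\cap\Lambda_p$ is unimodular, so $R_p\simeq M_2(\Z_p)$. For $p=41$, the same argument applies to the rescaled dual lattice. At $2$ the algebra is a division algebra, and $R_2$ consists of all its integral elements. The number of ramified places is even, so the algebra also ramifies at $p_0$. The determinant of $v^\perp\cap\Lambda_{p_0}$ has valuation one. Its even Clifford order thus has reduced discriminant $p_0$, and is maximal.

Hence $R$ is a maximal order of discriminant $2p_0$. The Euler number of the corresponding Shimura curve is $-\frac16(2-1)(p_0-1)$.
\end{proof}

\begin{lemma}\label{points}
The set $\mathcal C_6\cap\mathcal C_7$ contains two points which are not equivalent under $\Gamma$ and whose stabilizers have order at most $2$.
\end{lemma}

\begin{proof}
The vectors
$$u=(\tfrac12,-3,\tfrac12,\tfrac12),\quad w_1=(-7,1,2,1),\quad w_2=(0,0,1,0),\quad w_3=(0,0,1,1)$$
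have norms $41$, $82$, $-41$, $-82$ and lie in the kernel of $\ell$. By \eqref{cong}, the corresponding reflections preserve $\Z[\frac12]^4$, hence $\Lambda$. The product of the four norms is a square, so the product of reflections $\gamma=s_us_{w_1}s_{w_2}s_{w_3}$ belongs to $\Gamma$. The $w_i$ are orthogonal to $v_7$, and $(v_7,u)=-41$. Therefore
$$v_7':=\gamma v_7=v_7+u=(\tfrac12,-2,\tfrac12,\tfrac12).$$
We have $(v_6,v_7)=(v_6,v_7')=2$. This gives two points $P=\mathcal D_{v_6}\cap\mathcal D_{v_7}$ and $P'=\mathcal D_{v_6}\cap\mathcal D_{v'_7}$.

By Lemma \ref{disjoint} and \eqref{ell}, an element of $\Gamma$ sending $P$ to $P'$ would send the pair $v_6,v_7$ to the pair $v_6,v_7'$. Now a basis of a positive definite plane projects to a basis of the $(a,b)$-plane. The sign of the resulting determinant is preserved by the connected group $\mathrm{Spin}(V_\R)=SL_2(\R)^2$. Our two determinants are $1$ and $-2$, so there is no such element.

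In the same way, the stabilizer of $P$ fixes $v_6$ and $v_7$. It therefore comes from units of the even Clifford algebra of their orthogonal plane, which is $\Q(i)$. So it has order at most $2$. The same holds for $P'$, since $s_u$ maps the first pair to the second.
\end{proof}

\subsection{A divisibility property}

Let $\Gamma'\subset\Gamma$ be torsion free of finite index $n$, and put $Y=\Gamma'\backslash\mathcal D$. Let $C_m\subset Y$ be the image of $\mathcal C_m$. It is a smooth, possibly disconnected curve.

Write $K_Y=L_1+L_2$, where the $L_i$ are the conormal bundles of the tautological foliations. By transversality, $L_i|_C\simeq K_C$ for every component $C$ of $C_m$. Together with adjunction, this gives
\begin{equation}\label{adj}
L_i\cdot C=-e(C),\qquad K_Y\cdot C=-2e(C),\qquad C^2=e(C).
\end{equation}
By \eqref{euler}, $K_Y^2=2e(Y)=16n/3$.

\begin{prop}\label{relation}
The divisor $2(C_7-C_3+2C_6)$ is numerically equivalent to $K_Y$.
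\end{prop}

\begin{proof}
Put $\Delta=C_7-C_3+2C_6$. By Lemma \ref{points}, $C_6\cdot C_7\geq\frac n2+\frac n2=n$. Lemmas \ref{disjoint} and \ref{area} and \eqref{adj} then give
$$K_Y\cdot\Delta=2\bigl(1-\tfrac13+\tfrac23\bigr)n=\tfrac83n,\qquad
\Delta^2\geq\bigl(-1-\tfrac13-\tfrac43+4\bigr)n=\tfrac43n .$$
Hence $(2\Delta-K_Y)\cdot K_Y=0$ and $(2\Delta-K_Y)^2\geq0$. Since $K_Y$ is ample, the Hodge index theorem gives the result.
\end{proof}

\begin{prop}\label{even}
For a suitable $\Gamma'$, the line bundle $\OO_Y(C_3+C_7)$ is a square.
\end{prop}

\begin{proof}
We use the metaplectic extension of \cite[Theorem 4.7 and \S10]{BD}. Let $G$ be any absolutely simple simply connected group over $E$, split or not. Then there is a topological central extension of $G(\mathbb A_E)$ by $\{\pm1\}$ which splits over $G(E)$, and which is the nontrivial double cover at each real place where $G$ is $SL_2$.

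Take $G=SL_1(B)$. A profinite extension by a finite group splits over an open subgroup. So the extension splits over a compact open subgroup of the finite adelic points. Comparing the two splittings, we see that a finite index subgroup of $\OO^1$ lifts to the double cover of $SL_2(\R)^2$ that is nontrivial on both factors. In half-plane coordinates, this double cover carries the automorphy factor $\sqrt{(c_1z_1+d_1)(c_2z_2+d_2)}$. So for small enough $\Gamma'$ there is a line bundle $A$ on $Y$ with $4A=K_Y$.

By Proposition \ref{relation}, $C_3+C_7-2(A+C_3-C_6)$ is numerically trivial. On a further finite \'etale cover it lies in $\mathrm{Pic}^0$, and is then a square.
\end{proof}

\subsection{Proof of Theorem \ref{A}}

The curve $C=C_3+C_7$ is smooth, and $e(C)=-4n/3$. By Proposition \ref{even}, there is a smooth double cover $\pi:S\to Y$ branched along $C$. Let $\F$ be the pull-back of the tautological foliation $dz_1=0$.

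Near a point of $C$, transversality gives coordinates $(z_1,t)$ with $C=\{t=0\}$. Then $(z_1,\sqrt t)$ are coordinates on $S$. So $z_1$ is still a submersion on $S$, and $\F$ is regular and transversely hyperbolic, with conormal bundle $\pi^*L_1$.

Every leaf in $Y$ is dense, so it meets the transversal $C$. Its preimage in $S$ is a ramified double cover of it, hence is a single leaf. This preimage is dense because $\pi$ is open.

We have $K_S=\pi^*(K_Y+\frac12C)$ and $K_\F=\pi^*(L_2+\frac12C)$. By \eqref{adj},
$$c_1^2(S)=2\bigl(\tfrac{16}3+\tfrac83-\tfrac13\bigr)n=\tfrac{46}3n,\qquad
c_2(S)=2e(Y)-e(C)=\tfrac{20}3n,\qquad K_\F^2=2n .$$
Both $K_Y+\frac12C$ and $L_2+\frac12C$ are positive on the components of $C$, by \eqref{adj}. They are positive on all other curves, because the tautological foliations have no compact leaf. So both are ample by Nakai's criterion. Finally, compact quotients of the bidisk satisfy $c_1^2=2c_2$. \qed

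\section{Developing maps and Shafarevich dimension}

\subsection{Some known results}\label{known}

All variations of Hodge structure below are polarized. We use the following standard facts on a projective manifold \cite{Si,Zuc}.
\begin{itemize}
\item A complex variation is a direct sum of variations that are irreducible as local systems.
\item By the theorem of the fixed part, the Hodge circle at each point normalizes the connected algebraic monodromy group $G$. The subalgebra $F^0\g$ is parabolic, and the period map takes values in one $G$-orbit. In particular, the period map is constant if the monodromy is finite.
\item Cohomology with values in a variation has a Hodge decomposition. A closed $1$-form of pure total type is harmonic.
\end{itemize}

We call a complex local system {\bf integral Hodge} if it is a direct factor of the complexification of a variation defined over $\Z$. This property is stable under duals, tensor products, direct factors, and higher direct images by smooth projective morphisms. An integral Hodge local system of rank one has finite order \cite[4.2.8]{De}.

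Let $\rho$ be a linear representation of $\pi_1(X)$. Its Shafarevich map \cite{Ko} is an almost holomorphic fibration of $X$. It contracts a subvariety through a very general point if and only if $\rho$ has finite image on the fundamental group of the normalization of that subvariety. We denote by $d(\rho)$ the dimension of its base.

The number $d(\rho)$ depends only on $\ker\rho$, so it is invariant under Galois conjugation. It does not decrease when the kernel decreases. It is unchanged by finite \'etale covers, and $d(\rho\times\rho')\leq d(\rho)+d(\rho')$. If $Z\to X$ is dominant and $\rho$ is finite on the general fibers of a rational map $Z\dashrightarrow T$, then $d(\rho)\leq\dim T$.

We need the factorization theorem of Katzarkov and Zuo \cite{Ka,Zuo}; see also \cite{DYK}.

\begin{thm}\label{factor}
Let $G$ be an absolutely almost simple group over a $p$-adic field $k$. If $\rho:\pi_1(X)\to G(k)$ is Zariski dense and unbounded, then $d(\rho)\leq\rk G$.
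\end{thm}

\begin{lemma}\label{rigid}
Let $G$ be a complex almost simple group, and let $\rho:\pi_1(X)\to G$ be Zariski dense with $d(\rho)>\rk G$. Then $\rho$ is rigid. In every representation of $G$, it has algebraic integer traces and defines an integral Hodge local system.
\end{lemma}

\begin{proof}
Let $\rho'$ be the generic point of a component of $\Hom(\pi_1(X),G)_{\overline\Q}$ containing $\rho$. It is Zariski dense and defined over a finitely generated field. Since $\ker\rho'\subset\ker\rho$, we have $d(\rho')>\rk G$.

If some trace of $\rho'$ were not an algebraic integer, we could embed this field in a $p$-adic field so that the trace has absolute value greater than $1$. This contradicts Theorem \ref{factor}. So the traces are integral and constant on the component, and $\rho$ is rigid. By \cite[Theorem 5]{Si}, each local system attached to $\rho$ is a factor of a rational variation, all of whose complex factors are Galois conjugates of factors of that local system. As the traces are integral, this variation has a lattice.
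\end{proof}

\subsection{The rank of a developing map}

Let $G$ be the semidirect product of a connected complex semisimple group and a vector group. Let $\rho:\pi_1(X)\to G$ be Zariski dense, and let $M$ be an algebraic homogeneous space of $G$. The flat bundle $M_X=(\tilde X\times M)/\pi_1(X)$ and its connection are algebraic.

Let $Z\subset M_X$ be a smooth irreducible locally closed subvariety that dominates $X$. Projection to $M$ gives a {\bf developing map} $\delta:\tilde Z\to M$. Its fibers define an algebraic foliation on $Z$.

\begin{lemma}\label{rank}
There is a connected normal algebraic subgroup $N\subset G$ such that the generic rank of $\delta$ satisfies
$$\rk\delta\geq\dim(N\cdot m)+d(\rho\bmod N),\qquad m\in M.$$
If $\ker d\delta$ has no nonconstant rational first integral, one can take $N=G$.
\end{lemma}

\begin{proof}
Let $Z\dashrightarrow T$ be the fibration given by the field of rational first integrals. On a very general fiber $Z_t$, the foliation has a Zariski dense leaf \cite{Bo}. After shrinking, $Z\to T$ is a topological fibration, so the image of $\pi_1(Z_t)$ in $\pi_1(Z)$ is normal. Hence the identity component $N$ of the Zariski closure of $\rho(\pi_1(Z_t))$ is normal in $G$. It equals $G$ if $T$ is a point.

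We have $d(\rho\bmod N)\leq\dim T$ and $\rk\delta=\dim T+r$, where $r$ is the rank of $\delta$ on $Z_t$. It remains to prove $r\geq\dim(N\cdot m)$. We replace $Z_t$ by a finite cover of a Zariski open subset, so that its monodromy is Zariski dense in $N$ and $\delta$ has constant rank $r$.

For $z\in\tilde Z_t$, let $\Sigma_z\subset M$ be the image of a small neighborhood of $z$. Let $j_k(z)$ be its $k$-jet, a point of the variety of $k$-jets of $r$-dimensional submanifolds of $M$. The map $j_k$ is equivariant and constant on the leaves, and it defines an algebraic section of the associated flat bundle. The Zariski closure $J_k$ of its image is irreducible and $N$-stable. An $N$-invariant rational function on $J_k$ gives a rational first integral on $Z_t$, so it is constant. By Rosenlicht's theorem, $N$ has an open orbit in $J_k$.

Choose $z$ such that $j_k(z)$ lies in this orbit for all $k$. Such points are dense, by Baire's theorem. Let $v$ be tangent to $\Sigma_z$ at $\delta(z)$. Consider the elements $\xi\in\mathrm{Lie}\,N$ whose value at $j_k(z)$ is the derivative of $j_k$ in the direction $v$. They form a nonempty affine space, which decreases with $k$. So some $\xi$ works for all $k$. This $\xi$ has value $v$ at $\delta(z)$. It is tangent to $\Sigma_z$ to infinite order at that point, hence everywhere.

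Thus the algebra $\mathfrak h$ of elements of $\mathrm{Lie}\,N$ tangent to $\Sigma_z$ spans the tangent space of $\Sigma_z$. By analytic continuation, $\mathfrak h$ does not depend on $z$. So it is invariant under monodromy, and is an ideal of $\mathrm{Lie}\,N$.

In a semidirect product of a semisimple group and a vector group, every ideal is the sum of some simple factors and a submodule. This applies first to $G$ and then to $N$. So $\mathfrak h$ is the Lie algebra of a normal algebraic subgroup $H\subset N$. The image of $\tilde Z_t$ is tangent to the $H$-orbits, so it lies in one of them. This orbit is preserved by the monodromy, hence by $N$. So it is an $N$-orbit, and it has dimension $r$.
\end{proof}

We shall combine this lemma with an elementary observation.

\begin{lemma}\label{borel}
In an irreducible representation of a semisimple group, the sum of two proper subspaces stable under the same Borel subgroup is proper.
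\end{lemma}

\begin{proof}
The lowest weight line generates the representation under the Borel subgroup. So both subspaces lie in the sum of the other weight spaces.
\end{proof}

\section{The symmetric case}

We prove Theorem \ref{B}. After a finite \'etale cover, the monodromy $\rho$ takes values in $(\Aut D)^0$. Let $G$ be the complexification of this group, a simple adjoint group.

The map $f$ is the period map of a real variation on $\Ad\rho$. The monodromy Lie algebra is normalized by the Hodge circles of the points of an open subset of $D$, and these circles generate $(\Aut D)^0$. This algebra is nonzero, because $f$ is not constant. Hence $\rho$ is Zariski dense in $G$.

The map $f$ is constant on the Shafarevich fibers, so $d(\rho)\geq\dim D$. If equality holds, $\ker df$ is the Shafarevich fibration and we are in case (1). Assume now that
$$d(\rho)>\dim D .$$
A nontrivial flag manifold of $G$ has dimension at least $\rk G$, so Lemma \ref{rigid} applies. The trace field $k$ of $\Ad\rho$ is a number field. By \cite{Vi}, $G$ has a $k$-form $\mathbf G$ such that $\rho$ takes values in $\mathbf G(k)$. Since the traces are integral, $\rho$ preserves an $\OO_k$-lattice in $\mathrm{Lie}\,\mathbf G$. So its image lies in an arithmetic subgroup.

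For each embedding $\sigma:k\to\C$, the conjugate $\rho^\sigma$ is rigid. By \cite[Lemmas 4.4 and 4.5]{Si}, it underlies a variation of Hodge structure and takes values in a real form of Hodge type. So $\sigma$ is real, and $\Ad\rho^\sigma$ is a real variation of Lie algebras $\g$ of weight zero.

We claim that $F^{-1}\g=\g$. Suppose not. Let $M$ be a flag manifold of $\mathbf G^\sigma(\C)\simeq G$ with $\dim M=\dim D$, viewed as a conjugacy class of parabolic subalgebras. Let $Z\subset M_X$ be the set of pairs $(x,\mathfrak p)$ such that $\mathfrak p\cap F^0_x\g$ contains a Borel subalgebra.

The pairs of parabolic subalgebras of these two types that share a Borel subalgebra form a single orbit. So a tangent vector to $Z$ moves the pair $(F_x^0\g,\mathfrak p)$ by an element of $\g$. By Griffiths transversality, this element lies in $F^{-1}_x\g$. The image of $d\delta$ is therefore contained in $(F^{-1}_x\g+\mathfrak p)/\mathfrak p$. By Lemma \ref{borel}, $\rk\delta<\dim D$. On the other hand, Lemma \ref{rank} gives $\rk\delta\geq\dim D$, whether $N$ is trivial or the whole group. This proves the claim.

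So $\g$ has only the types $(-1,1)$, $(0,0)$, $(1,-1)$. Either $\mathbf G^\sigma(\R)$ is compact, or its symmetric space $D_\sigma$ is Hermitian and the period map is an equivariant holomorphic map $f_\sigma:\tilde X\to D_\sigma$.

Let $D'$ be the product of the $D_\sigma$ for $\sigma\neq\mathrm{id}$. After a finite \'etale cover, $\rho$ takes values in a torsion free arithmetic subgroup $\Gamma$ of the identity component of $\mathbf G(k\otimes\R)$. The maps $f$ and $f_\sigma$ define a holomorphic map $\Psi:X\to\Gamma\backslash(D\times D')$. It is algebraic, because the target is quasi-projective. Since $\rho$ is trivial on the fibers of $\Psi$, we have $\dim D+\dim D'\geq d(\rho)$. Hence $\dim D'>0$. \qed

\section{Euclidean directions}

We prove Theorem \ref{C}. Let $\F$ be the foliation of the datum. The absence of first integrals is preserved by finite \'etale covers, and we pass to such covers freely. In particular, the monodromy groups of the finitely many local systems considered below are torsion free, with connected Zariski closure.

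\subsection{A dimension inequality}

Let $W$ be an irreducible direct factor of the complex variation $\V_\C$ such that $k=\rk W^{-1,0}>0$. We call such a factor {\bf relevant}. Every irreducible factor is relevant or is the complex conjugate of a relevant one.

The component $\eta_W$ of $\eta$ is closed of type $(0,0)$, hence harmonic. It is nonzero, so its class $\alpha\in H^1(X,W)$ is nonzero. We write $(W,\alpha)$ for the corresponding affine representation.

Let $G$ be the derived group of the algebraic monodromy group of $W$, and let $G_j$ be its almost simple factors. After a finite cover, we can write
$$W=\chi\otimes W_1\otimes\dots\otimes W_t ,$$
where $\chi$ has rank one and $W_j$ comes from a Zariski dense representation $\rho_j$ in the simply connected cover of $G_j$.

The period map $x\mapsto F^0_xW$ takes values in a flag manifold $G/P=\prod G_j/P_j$. Its fibers contain the leaves of $\F$, so they have no first integral. By Lemma \ref{rank}, the period map has rank $\dim G/P$. Its $j$-th component is constant on the Shafarevich fibers of $\rho_j$. Hence
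\begin{equation}\label{partial}
d\Bigl(\prod_{j\in J}\rho_j\Bigr)\geq\sum_{j\in J}\dim G_j/P_j\quad\text{for every set of indices }J.
\end{equation}
The inequality is strict when the right side is positive. Otherwise the Shafarevich map would give first integrals of $\F$.

Put $m(W)=\dim G/P+k$. The period map and $\eta_W^{1,0}$ together cut out a distribution of codimension $m(W)$ that contains $\F$. On a general Shafarevich fiber of $(W,\alpha)$, the period map is constant. The form $\eta_W$ is harmonic and exact there, so it vanishes. The same reasoning then gives
\begin{equation}\label{big}
d(W,\alpha)>m(W),\qquad m(W)\leq q .
\end{equation}

\subsection{Integrality of the linear holonomy}

\begin{lemma}\label{jump}
Let $Z$ be a projective manifold and $W'$ an integral Hodge local system on it. Let $\chi$ be a character of infinite order and $0\neq\alpha\in H^1(Z,W'\otimes\chi)$. Then $Z$ fibers over a curve in such a way that, on the general fiber, $\alpha$ vanishes and $W'\otimes\chi$ has a nonzero flat section.
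\end{lemma}

\begin{proof}
Twisting $W'$ by a character of finite order, we may assume that $\chi$ comes from the Albanese variety. Let $\LL$ be a variation over $\Z$ with factor $W'$. Consider the characters $\chi'$ of the Albanese variety with $h^1(\LL\otimes\chi')\geq h^1(\LL\otimes\chi)$. By \cite[Theorem 1.4]{Sch}, they form a finite union of torsion translates of character groups of quotient abelian varieties. So after another twist of finite order, there is a nonconstant morphism $b:Z\to B$ to an abelian variety such that $\chi$ comes from $B$, and $H^1(Z,\LL\otimes b^*\chi')\neq0$ for all characters $\chi'$ of $B$.

Let $n=\dim Z$. For general $\chi'$, the twist by $\chi'$ of a perverse sheaf on $B$ has cohomology only in degree $0$ \cite{KW}. Hence the perverse cohomology of $Rb_*\LL_\C[n]$ is nonzero in degree $1-n$. But it vanishes in all degrees of absolute value greater than $\dim(Z\times_BZ)-n$. So $\dim(Z\times_BZ)\geq2n-1$, which means that $b(Z)$ is a curve.

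Let $Z\to C$ be the Stein factorization of $b$. If $\alpha$ were nonzero on the general fiber, $\chi^{-1}$ would be a factor of the first direct image of $W'$ over an open subset of $C$. It would then have finite order. So $\alpha$ vanishes on the general fiber. Since $\alpha$ remains nonzero on Zariski open subsets of $Z$, the Leray sequence gives the flat section.
\end{proof}

\begin{prop}\label{integral}
Every relevant factor $W$ is integral Hodge.
\end{prop}

\begin{proof}
Call $j$ {\bf small} if $d(\rho_j)\leq\rk G_j$. Write $W=W'\otimes U$, where $U$ is the tensor product of $\chi$ and the small $W_j$. By Lemma \ref{rigid}, $W'$ is integral Hodge.

By the strict form of \eqref{partial}, $P_j=G_j$ for small $j$. So the small factors act on $W/F^0W$, and this module is a sum of copies of $U$. Thus $k\geq\rk U$.

Let $X\dashrightarrow T$ be the Shafarevich map of the product of the small $\rho_j$, and let $Z$ be a very general fiber. Since $\rk W_j>\rk G_j$, we have
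$$\dim T\leq\sum_{j\text{ small}}\rk G_j\leq\rk U-1\leq k-1 .$$
Comparing with \eqref{big}, we obtain
\begin{equation}\label{two}
d\bigl((W,\alpha)|_Z\bigr)\geq2 .
\end{equation}

The image of $\pi_1(Z)$ in $\pi_1(X)$ is normal, and $W$ is irreducible with connected monodromy group. By Clifford's theorem, $W|_Z$ is a multiple of one irreducible local system.

If $\alpha|_Z=0$, the Leray sequence gives a nonzero flat section of $W|_Z$. Then $W|_Z$ is trivial, which contradicts \eqref{two}. So $\alpha|_Z\neq0$.

Suppose that $\chi|_Z$ has infinite order. Since $W|_Z$ is a multiple of $(W'\otimes\chi)|_Z$, Lemma \ref{jump} applies. The flat sections along the fibers of the resulting fibration form a nonzero local subsystem of $W|_Z$. As $W|_Z$ is isotypic, $W$ is trivial on these fibers, and so is $(W,\alpha)$. This again contradicts \eqref{two}.

So $\chi|_Z$ is trivial, and $U$ descends to an open subset of $T$. The nonzero classes $\alpha|_Z$ embed $U^*$ in the first direct image of $W'$. Hence, on a Zariski open subset of $X$, $U$ is a factor of a variation over $\Z$. We may keep only the part of this variation whose complex factors are Galois conjugates of $U$. That part has trivial local monodromy, so it extends to $X$ by Griffiths' extension theorem. Thus $U$ is integral Hodge, and so is $W$.
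\end{proof}

\subsection{Construction of the abelian scheme}

Group the irreducible factors of $\V_\C$ into classes under Galois conjugation. This splits $\V$ as a sum of real variations $\V_i$. It suffices to treat each $\V_i$ separately, so we assume that there is only one class.

By Proposition \ref{integral}, there is a variation $\LL$ over $\Z$ whose complex factors are exactly the Galois conjugates of $W$. Consider the rational variation of weight $-1$
$$\U=\LL_\Q\otimes H^1(X,\LL_\Q)^* .$$
It has a lattice. It also has a tautological class $u\in H^1(X,\U)$, which is of type $(0,0)$.

The map $\Hom(\U_\R,\V)\to H^1(X,\V)$, $\varphi\mapsto\varphi(u)$, is a surjective morphism of real Hodge structures. So there is a morphism of variations $\varphi:\U_\R\to\V$ with $\varphi(u)=[\eta]$.

Write $\U=\U_1\oplus\U_2$, where $\U_1$ is the largest rational subvariation of type $\{(-1,0),(0,-1)\}$. Decompose $u=u_1+u_2$ accordingly, and let $\eta_1,\eta_2$ be the harmonic representatives. Then
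$$\eta=\varphi(\eta_1)+\varphi(\eta_2).$$

Choose a lattice in $\U_1$ for which $u_1$ is integral. It defines an abelian scheme $A\to X$. A suitable primitive of $\eta_1$ has its periods in this lattice, so it defines a section $s$ of $A$. This section is holomorphic because $\eta_1$ is complex linear, and $\eta_s=\eta_1$. It remains to control $\eta_2$.

\begin{lemma}\label{error}
\begin{enumerate}
\item The pair $(\U_2,\eta_2)$ is pulled back by the Shafarevich map of $\LL$.
\item If $u_2\neq0$, then $d(\LL)<m(W)$ for every relevant factor $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The local system $\U_2$ is trivial on a general Shafarevich fiber $Z$. The classes $u_2|_Z$ define a morphism of rational variations from $H_1(Z,\Q)$ to $\U_2$. Its image has type $\{(-1,0),(0,-1)\}$, so it is zero. The harmonic form $\eta_2|_Z$ therefore vanishes. Being closed, $\eta_2$ descends to the base.

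(2) By (1), $\LL$ is not trivial. As $W$ has trivial determinant, its monodromy group is the nontrivial semisimple group $G$.

Choose a simple rational factor $\MM$ of $\U_2$ on which $u$ has a nonzero component $u_\MM$. We first check that no nonzero flat map $\MM_\C\to\LL_\C$ kills $u_\MM$. These maps form the complexification of a rational Hodge substructure $K\subset\Hom(\MM,\LL_\Q)$. If $K\neq0$, evaluation is a nonzero morphism of variations $\MM\to\LL_\Q\otimes K^*$ that kills $u_\MM$. Since $\MM$ is simple, this morphism is split injective, which is absurd.

The variation $\MM$ is real and is not of type $\{(-1,0),(0,-1)\}$. So $\MM_\C$ has an irreducible factor $W^\sharp$ with $F^{-1}W^\sharp\neq W^\sharp$. By what we just checked, the component of $u$ in $H^1(X,W^\sharp)$ is nonzero. Hence the corresponding affine representation $\rho^\sharp$ has no fixed point. As $W^\sharp$ is irreducible, $\rho^\sharp$ is Zariski dense in $G^\sharp\ltimes W^\sharp$, where $G^\sharp$ is the monodromy group of $W^\sharp$.

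Let $g:\tilde X\to W^\sharp$ be a primitive of the harmonic representative of this class. The class has type $(0,0)$, so $\overline\partial g$ has values in $F^0$ and $dg$ has values in $F^{-1}$. In particular, the affine subspace $g(x)+F^0_x$ depends holomorphically on $x$.

Now $W^\sharp$ is a Galois conjugate of $W$. The conjugate of $F^0W$ is a subspace $W_0\subset W^\sharp$ of codimension $k$, whose $G^\sharp$-orbit is a flag manifold of dimension $\dim G/P$. Let $M$ be the variety of affine subspaces of $W^\sharp$ with direction in this orbit. It is homogeneous under $G^\sharp\ltimes W^\sharp$, and $\dim M=m(W)$.

Let $Z\subset M_X$ be the set of pairs $(x,\Pi)$ such that
\begin{itemize}
\item $\Pi$ meets $g(x)+F_x^0$;
\item the direction $\Pi_0$ of $\Pi$ is stable under a Borel subalgebra of $F^0_x\g^\sharp$.
\end{itemize}
It is an algebraic subbundle of $M_X$, whose fibers are orbits of the connected groups $F^0_xG^\sharp\ltimes F^0_xW^\sharp$.

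Along a germ of curve in $Z$, we can choose a point $p_t\in\Pi_t\cap(g(x_t)+F^0_{x_t})$ depending smoothly on $t$. By Griffiths transversality, its velocity lies in $F^{-1}_x$. The class of this velocity modulo $\Pi_0$ is the image of the velocity of $\Pi_t$ under a surjection $T_\Pi M\to W^\sharp/\Pi_0$ that depends only on $p_0$. By Lemma \ref{borel}, $F^{-1}_x+\Pi_0\neq W^\sharp$. Hence $\rk\delta<\dim M$.

Lemma \ref{rank} now gives a connected normal subgroup $N$ with
$$d(\rho^\sharp\bmod N)<\dim M-\dim(N\cdot m).$$
If $N$ is not trivial, it is generated by $W^\sharp$ and some simple factors of $G^\sharp$. The inequality then contradicts \eqref{partial}, applied to the remaining factors. So $N$ is trivial, and $d(\LL)\leq d(\rho^\sharp)<m(W)$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{C}]
Put $\beta=\varphi(\eta_2)$. By Lemma \ref{error} and \eqref{big}, either $\beta=0$, or $(\V,\beta)$ is pulled back from a variety of dimension less than $q$.

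It remains to see that $\varphi(\U_{1,\R})=\V$. If not, some relevant factor $W$ is orthogonal to $\varphi(\U_{1,\R})$. Then $\eta_W$ is a component of $\beta$. So $u_2\neq0$, and $d(W,\alpha)=d(\LL)$ by Lemma \ref{error}(1). Now \eqref{big} contradicts Lemma \ref{error}(2).
\end{proof}

\section{Riemannian foliations with a dense leaf}

We prove Theorem \ref{D}. We may take the transverse metric to be Hermitian. By Molino's theory \cite{Mo}, the closure of the holonomy pseudogroup is a transitive Lie pseudogroup of holomorphic isometries, with compact isotropy group $K$. Basic forms correspond to $K$-invariant forms at one point.

\subsection{The transverse model}

Let $\omega$ be a K\"ahler form on $X$ and $r=\dim X-q$. The pairing $\int_Xa\wedge b\wedge\omega^r$ is perfect on basic forms. So there is a unique real basic $2$-form $T$ such that
$$\int_XT\wedge b\wedge\omega^r=\int_Xb\wedge\omega^{r+1}$$
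for all basic $b$ of degree $2q-2$. Comparing types shows that $T$ has type $(1,1)$. Taking $b$ exact shows that $T$ is closed. Taking for $b$ the $K$-average of a positive form shows that $T$ is positive. So $\F$ has a locally homogeneous transverse K\"ahler metric.

In the Lie algebra of the pseudogroup, the isotropy algebra is the kernel of the $2$-cocycle defined by $T$. It is thus the Lie algebra of a stabilizer in the associated affine coadjoint action. So it integrates to a closed subgroup of the simply connected group. The quotient $M$ is a simply connected homogeneous K\"ahler manifold. Its local isometries extend to global ones, so $\F$ is defined by an equivariant submersion $\tilde X\to M$.

By the theorem of Dorfmeister and Nakajima \cite{DN}, $M$ is a holomorphically trivial bundle over a homogeneous bounded domain $D$. Each fiber is the K\"ahler product of a flat $\C^k$ and a flag manifold $Y$. Automorphisms of $M$ respect the projections $M\to M'=D\times\C^k\to D$. Integrating $T^{\dim Y+1}$ along $Y$ gives an invariant K\"ahler form $T'$ on $M'$, which is flat on the fibers of $M'\to D$.

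\subsection{The base is symmetric}

Let $f:\tilde X\to D$ be the induced submersion, and let $H$ be the closure of its monodromy group in $\Aut D$. The orbits of $H$ are closed. Since $\F$ has a dense leaf, one of them contains $f(\tilde X)$. So $H$ is transitive.

Suppose $H^0$ is not unimodular. Then the modular character gives an $H$-invariant $1$-form on $D$ with constant nonzero divergence. So the invariant volume form is the differential of an invariant form. Its pull-back to $X$ is then exact, semipositive and nonzero, which is impossible on a compact K\"ahler manifold. Hence $H^0$ is unimodular. By Hano's theorem \cite{Ha}, a bounded domain with a transitive unimodular group is symmetric.

\subsection{The fibers form a variation of Hodge structure}

The $T'$-orthogonal spaces to the fibers of $M'\to D$ define a connection. It is complete, by homogeneity. Its parallel transport preserves the symplectic forms of the fibers, because $T'$ is closed. We show that it is affine and flat.

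Write $T'=i\partial\overline\partial\Phi$, and let $s$ be a coordinate on $D$. Fix one fiber, with Euclidean coordinates $w_\alpha$. Along the horizontal lift of $\partial_s$, the complex structure of this fiber varies by the tensor $(\Phi_{s\bar\alpha\bar\beta})$. This tensor is bounded on the fiber, by homogeneity.

All the fibers are flat, so $\log\det(\Phi_{\alpha\bar\beta})$ is pluriharmonic on each of them. Differentiating in $s$ gives $\Delta^2\Phi_s=0$ on our fiber. So the functions $\Phi_{s\bar\alpha\bar\beta}$ are bounded and biharmonic on $\C^k$, hence constant. The metric of the fiber therefore varies by a parallel tensor, and parallel transport is affine.

The curvature of the connection on two horizontal vectors $a,b$ is the Hamiltonian vector field of $T'(a,b)$ on the fiber. This field is affine, so $T'(a,b)$ is a polynomial. It is also bounded, hence constant. So the connection is flat.

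We obtain an equivariant identification $M'=D\times V$, where $V$ is a real affine symplectic space. The complex structure preserves both factors, and on $\{z\}\times V$ it is invariant under translations. So translations are holomorphic. It follows that the kernel $V_z^{0,-1}$ of the map from $V_\C$ to the holomorphic vertical tangent space depends holomorphically on $z$.

Thus the linear part of the monodromy on $V$ is a polarized real variation $\V$ of the required type. The differential $\eta$ of the map $\tilde X\to V$ is closed and complex linear. So $(f,\V,\eta)$ is a Kuga datum. Its foliation, and the foliation of each component of $f$, contain $\F$. They have a dense leaf, hence no first integral, and Theorems \ref{B} and \ref{C} apply as stated. \qed

\end{document}
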